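\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\n}{\mathfrak n}
\newcommand{\uu}{\mathfrak u}
\newcommand{\z}{\mathfrak z}
\newcommand{\cl}[1]{\mathcal{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Computing the Lie Algebra of the Differential Galois Group in Polynomial Time}
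\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $[A]:Y'=AY$ be a linear differential system whose coefficients are rational functions over a number field, and let $\g$ be the Lie algebra of its differential Galois group.

We give a deterministic algorithm which computes $\g$ in a number of bit operations polynomial in the dimension, the degree and the bit length of $A$, and in the magnitude of its local exponents. Nothing is assumed about the group or the singularities. Within the same bound one decides whether $[A]$ is in reduced form and whether its solutions are algebraic or Liouvillian, and one expands a reduction matrix. The main step is an algorithm, polynomial in the genus, for the linear relations between points of a Jacobian. It also decides in polynomial time whether an algebraic function has an elementary integral.
\end{abstract}
\maketitle

\section{Introduction}

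Computing the differential Galois group $G$ of a system $[A]:Y'=AY$ of dimension $n$ is known as the direct problem. Over $\overline\Q(x)$ it was solved by Compoint and Singer \cite{CS} for reductive groups and by Hrushovski \cite{Hr} in general. Hrushovski expected his algorithm to be at most doubly exponential. Its first step approximates $G$ by a group of bounded degree. Improving on Feng \cite{Fe}, Amzallag, Minchenko and Pogudin \cite{AMP} brought this degree down to $(4n)^{3n^2}$, and they showed that no bound below $n!$ is possible.

Many applications need only the Lie algebra $\g$ of $G$. Aparicio-Monforte, Compoint and Weil \cite{ACW} approached it through reduced forms, which they characterized by semi-invariants. This led to algorithms for $\g$ by Barkatou, Cluzeau, Di Vizio and Weil \cite{BCDW} in the absolutely irreducible case and by Dreyfus and Weil \cite{DW} in the reducible case. But is $\g$ accessible at less than exponential cost? To our knowledge no polynomial bound was known, even for deciding whether $\g=0$. That is Fuchs' problem on algebraic solutions, which Singer \cite{Si} proved decidable; see \cite{BSS} for its present state.

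We show (theorem~\ref{main}) that \emph{for every system over a number field, $\g$ can be computed in deterministic time polynomial in the size of $A$ and in the magnitude $E(A)$ of its local exponents}. The dimension $n$ is not fixed. Within the same bound one can decide whether $[A]$ is in reduced form, whether its solutions are algebraic or Liouvillian, and whether $G^\circ$ is abelian, as required by the Morales--Ramis test (corollary~\ref{decide}). One can also expand a reduction matrix to any given order (corollary~\ref{reduction}).

The main difficulty lies in the central torus of $G^\circ$. As in \cite{CS}, it leads to Abel's problem: which combinations of given algebraic functions are logarithmic derivatives of algebraic functions? This is a question on points of a Jacobian, whose genus grows with $n$ and whose torsion may be exponentially large. It is decidable by reduction modulo primes, following Risch \cite{Ri}, or by heights, following Masser \cite{Ma}; Combot \cite{Co} studies the superelliptic case. We solve it in polynomial time (theorems~\ref{relations} and~\ref{abel}). It follows that integrability of an algebraic function in finite terms is decidable in polynomial time (corollary~\ref{elementary}). No exponent enters these three statements.

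The main theorem has some limits. The time is polynomial in $E(A)$, not in its logarithm; a rational solution can already have degree $E(A)$. The degree of the polynomial is a very large absolute constant, and we make no practical claim. We do not compute $G/G^\circ$. Finally, the proof uses the classification of finite simple groups, through a theorem of Guralnick and Tiep \cite{GT}.

The plan is the following. Section~\ref{s:basic} fixes the notation and the model of computation. Section~\ref{s:sub} computes submodules. Section~\ref{s:jac} treats Jacobians and Abel's problem, and uses no Galois theory. Section~\ref{s:red} computes $\g$ when $G$ is reductive, and section~\ref{s:gen} gives the general procedure. Two examples close the paper.

\section{Linear Differential Systems and their Size}\label{s:basic}

\subsection{Differential Galois Group and Reduced Forms}

Let $F\subset C=\overline\Q\subset\C$ be a number field, let $k=C(x)$, and let $A\in\Mat(n,F(x))$. Our reference for differential Galois theory is \cite{PS}. Let $S$ consist of the poles of $A$ and of $\infty$. After a translation of $x$ we have $0\notin S$. Let $\hat U\in GL_n(F[[x]])$ be the fundamental matrix with $\hat U(0)=\Id$. The Galois group acts by $\hat U\mapsto\hat Ug$, which fixes embeddings $G\subset GL_n(C)$ and $\g\subset\Mat(n,C)$.

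Let $\cl M=(k^n,\partial-A)$ be the differential module. Its submodules $\cl N$ correspond to the $G$-stable subspaces $W$ of $V=C^n$: over $C((x))$, the space $\cl N$ is spanned by $\hat UW$. Thus $W$ is the \emph{fibre} of $\cl N$, that is, the set of values at $0$ of the vectors of $\cl N$ which are regular there. The same holds in all tensor constructions.

As in \cite{ACW}, we put $P[A]=P^{-1}(AP-P')$. The system is in \emph{reduced form} if $A\in\g(\overline k)$, and $P\in GL_n(\overline k)$ is a \emph{reduction matrix} if $P[A]\in\g(\overline k)$. Our choice of basis does not affect the first notion. Indeed, if $A$ lies in a constant conjugate of $\g(\overline k)$, then $\hat U$ and $G$ lie in the corresponding conjugate of $G^\circ$, which is therefore $G^\circ$.

\subsection{Sizes and Standard Operations}

All algorithms are deterministic, and time is counted in bit operations. The field $F$ is part of the input. Polynomials and matrices are written densely, and the \emph{size} of an object is its bit length. A quantity is \emph{small} if it is bounded by a polynomial, with absolute effective coefficients, in the size of the input. When the input is a differential system, we add to its size the integer $E(A)$ of definition~\ref{defE}.

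The following operations take polynomial time.
\begin{enumerate}
\item Linear algebra over $F$ and over $F(x)$. This includes finding the associative or Lie algebra generated by given matrices, which has a basis of words of small length.
\item Factoring polynomials over $F$ in a bounded number of variables \cite{Le}. This includes splitting an \'etale algebra over $F$ or $F(x)$ into fields.
\item Computing Puiseux expansions of an algebraic function to a small precision \cite{Ch}. With 1 and 2, this gives the divisors of functions and differentials on a curve, and the Riemann--Roch spaces of divisors with small multiplicities.
\end{enumerate}
A bounded number of these operations may be composed freely. In longer loops we shall bound the size of the intermediate results. We never form a splitting field.

\subsection{Local Exponents}

Let $a\in\PP^1(C)$, with local parameter $t=x-a$ or $t=1/x$. The system has a formal fundamental matrix at $a$. Its entries are formal sums of terms $c\,e^qt^\lambda(\log t)^j$, where $q$ is a polynomial without constant term in a root of $1/t$ (\cite{PS}, chap.~3). The \emph{order} $\ord_a$ of such a sum is the least value of $\operatorname{Re}\lambda$ which occurs. It is additive on products. The order of a vector is the least order of an entry.

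\begin{definition}\label{defE}
We write $E(A)$ for the least integer $E\ge0$ such that all formal solutions of $[A]$, at all points, have order at least $-E$.
\end{definition}

For a Fuchsian system $\sum A_i/(x-a_i)$, any integer which bounds the moduli of the eigenvalues of the residues, including the one at $\infty$, also bounds $E(A)$.

Let $r\in k$, and let $\varphi_a$ be a nonzero formal solution of $\varphi'=r\varphi$ at $a$. Its order is the real part of the residue of $r\,dx$ at $a$. This gives the Fuchs relation
\begin{equation}\label{fuchs}
\sum_a\ord_a\varphi_a=0 .
\end{equation}

\begin{lemma}\label{expo}
\begin{enumerate}
\item The number $E$ remains small under duals, direct sums, tensor products with a bounded number of factors, gauge transformations of small size, and passage to the diagonal blocks of a block triangular system.
\item There is a small $c$ such that $\ord_aZ\ge\min(0,\ord_a(Z'-AZ))-c$ for all $Z\in k^n$ and all $a$. For $a\notin S$ one may take $c=0$.
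\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be a formal fundamental matrix at $a$. The order of $\det U$ is at least $-nE(A)$ for $a\in S$ and is zero elsewhere. By \eqref{fuchs} it is at most $nE(A)|S|$. This bounds the order of $U^{-1}$ from below and settles the case of the dual. The other cases of 1 are immediate. For 2, use the identity $(U^{-1}Z)'=U^{-1}(Z'-AZ)$ and the inequality $\ord u\ge\min(0,\ord(t\,du/dt))$, which holds for every formal sum $u$.
\end{proof}

The algorithms below use an upper bound for $E(A)$. It need not be supplied with the input.

\begin{lemma}\label{findE}
A small upper bound for $E(A)$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
We treat the points $a\in S$ one at a time, over $F(a)$. Call a formal solution \emph{regular} if it involves no exponential. The module $\End\cl M$ is self-dual, so by lemma~\ref{expo} the orders of its nonzero solutions are small in absolute value. Convert it to a scalar equation with the explicit cyclic vector of \cite{Ka}. By the method of Frobenius, the orders of the regular solutions agree with the real parts of the indicial roots, up to a small computable error. We can therefore compute a small $e$ such that all regular solutions of $\End\cl M$ have order at least $-e$. Since the integer indicial roots are small, we can also compute the algebra of Laurent series solutions of $\End\cl M$ to any small precision.

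Let $\Pi$ be a primitive central idempotent of this algebra over $C$. It is defined over an extension of small degree. Take a fundamental matrix of $[A]$ whose columns $y_i$ each involve a single exponential $e^{q_i}$, and such that $y_1,\dots,y_r$ span the image of $\Pi$. Let $z_j$ be the rows of its inverse. We have $z_jy_j=1$, and $y_iz_j$ is a regular solution of $\End\cl M$ when $q_i=q_j$. Hence
\[
\ord y_j+\ord z_j\le0,\qquad \ord y_i+\ord z_j\ge-e\quad\text{if }q_i=q_j .
\]
So two solutions with the same exponential have orders differing by at most $e$. The $q_1,\dots,q_r$ are conjugate under the formal monodromy, because the projectors attached to its orbits are central idempotents. The formal monodromy preserves orders. Thus the orders of $y_1,\dots,y_r$ differ by at most $e$.

Put $\mu=\ord(y_1\wedge\dots\wedge y_r)$. Then
\[
\sum_{i\le r}\ord y_i\le\mu\le-\sum_{i\le r}\ord z_i\le\sum_{i\le r}\ord y_i+re ,
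\]
so $|\ord y_i-\mu/r|\le2e$ for $i\le r$. Finally, $\mu$ is the real part of the residue of the trace of the system in a basis of the lattice $\operatorname{im}\Pi\cap C[[t]]^n$. It is computed from a truncation of $\Pi$. Doing this for every $\Pi$ gives the bound.
\end{proof}

\section{Submodules of a Differential Module}\label{s:sub}

The next lemma belongs to a known family of consequences of the Fuchs relation; see Bertrand and Beukers \cite{BB} and Bostan, Rivoal and Salvy \cite{BRS}. We prove the form that we need. Put $D=nE(A)|S|$.

\begin{lemma}\label{degree}
\begin{enumerate}
\item The Pl\"ucker coordinates of a submodule of $\cl M$, taken as coprime polynomials, have degree at most $D$.
\item Let $y\in C[[x]]^n$ be a solution, and let $p$ be a row of polynomials of degree at most $D$. If $py\ne0$, then $\ord_0(py)$ is small.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be the Pl\"ucker vector. It spans a submodule of an exterior power. So at each point $a$ the exterior product of a basis of formal solutions of the submodule is $\varphi_aw$, where the $\varphi_a$ satisfy one first order equation. The order of $w$ is $0$ at finite points and $-\deg w$ at infinity. Summing the orders and using \eqref{fuchs} gives $-\deg w\ge-D$.

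For 2, let $q$ be the denominator of $A$, and let $b$ bound the degrees of $q$ and $qA$. Put $p_0=p$ and $p_{j+1}=q(p_j'+p_jA)$. Then $p_jy=(q\partial)^j(py)$ and $\deg p_j\le D+jb$. Let $r$ be the rank of the family $(p_j)$. The rows $p_0,\dots,p_{r-1}$ map $\cl M$ onto a module of dimension $r$. At each point $a$, the determinant of a fundamental matrix of this quotient has the form $\varphi_a=\det(p_jy_i)$, where the $y_i$ are solutions of $[A]$. Its order is at least $0$ outside $S$, at least $-nE(A)$ at the finite points of $S$, and at least $-nE(A)-n(D+nb)$ at infinity. By \eqref{fuchs}, $\ord_0\varphi_0\le D+n(D+nb)$. At $0$ we may take $y_1=y$, and then $\ord_0\varphi_0\ge\ord_0(py)-n$.
\end{proof}

Relations can now be read from truncated series, as is done in \cite{Hr,Fe,BRS}. We shall need only linear relations.

\begin{proposition}\label{span}
Given $v_1,\dots,v_r\in F^n$, the smallest $G$-stable subspace containing them and the corresponding submodule are defined over $F$ and can be computed in polynomial time. The same holds for the algebra spanned by $G$ in $\Mat(n,C)$.
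\end{proposition}
\begin{proof}
A row $p\in k^n$ annihilates this submodule $\cl N$ if and only if $p\hat Uv_i=0$ for all $i$, since these relations are preserved by $G$. By lemma~\ref{degree}(1) and Cramer's rule, the annihilator is spanned by polynomial rows of degree at most $D$. By lemma~\ref{degree}(2), these rows are the solutions of a linear system over $F$ which involves a small number of Taylor coefficients of $\hat U$. These coefficients have small size. This gives $\cl N$.

The fibre of $\cl N$ is the set of values at $0$ of its polynomial vectors of degree at most $D$. To see this, apply Cramer's rule with a Pl\"ucker coordinate which does not vanish at $0$. For the last assertion, apply the first to the direct sum of $n$ copies of $[A]$ and to the vector $\Id$.
\end{proof}

\section{Relations in Jacobians and Abel's Problem}\label{s:jac}

In this section the input contains a plane equation of a smooth projective geometrically irreducible curve $X$ over $F$, of genus $g$. After an extension of $F$ of small degree, we have a point $o\in X(F)$ of small size. Let $J$ be the Jacobian. We write $\langle\ ,\ \rangle$ for the N\'eron--Tate pairing of its principal polarization, and $|c|=\langle c,c\rangle^{1/2}$. This is a Euclidean norm on $J(F)\otimes\mathbb R$ (\cite{BG}, chap.~9).

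Our first aim is to compare $|c|$ with the size of $c$, with polynomial loss. For torsion points on modular curves, comparisons of this kind were obtained by Arakelov theory in \cite{EC}. We proceed instead by making a formula of Mumford \cite{Mu} effective.

\subsection{A Model of the Curve and of its Jacobian}

Put $\delta=2g+3$. By \cite{GLP}, a smooth irreducible curve of degree $\delta$ in $\PP^3$ is cut out as a scheme by forms of degree $\delta$, and for $e\ge\delta$ the forms of degree $e$ give all sections of $\cl O(e)$ on it.

A basis $f_0,\dots,f_{g+3}$ of $L(\delta o)$ embeds $X$ in $\PP^{g+3}$. The secant variety has dimension at most $3$ and degree at most $\delta^2$. A given point lies on at most $g+3$ of the hyperplanes $\sum a^if_i=0$, $a\in\mathbb N$. Cutting four times, we find four values $a\le(g+3)\delta^2$ whose hyperplanes have no common point on the secant variety. They define an embedding in $\PP^3$. We find such a quadruple by trying them all: it suffices to test whether the monomials of degree $\delta$ in the four functions span $L(\delta^2o)$.

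From now on $X\subset\PP^3$ is smooth of degree $\delta$, with equations $F_1,F_2,\dots$ of small size. It is not planar, in view of its genus. Let $W_e$ be the span of a maximal set of monomials of degree $e$ which are linearly independent on $X$. The integer $e$ will always be small. Let $H$ be the divisor of $x_0$, and let $R$ be the divisor of $x_0dx_1-x_1dx_0$. These divisors are effective, of degrees $\delta$ and $2\delta+2g-2$, and they have small size.

For $c\in J(\overline\Q)$, let $m\le g$ be least such that $c+mo$ is the class of an effective divisor $D$. This divisor is unique, and we put $Z(c)=D-mo$. We encode a class $c\in J(F)$ by the Chow form of $D$, with first nonzero coefficient $1$. This encoding depends only on $c$. Riemann--Roch spaces give it in polynomial time from any divisor with small multiplicities in the class. In particular, one addition in $J(F)$ takes time polynomial in the sizes of the summands.

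\subsection{Local Estimates}

For a place $v$ of $F$, let $\C_v$ be the completed algebraic closure, with the absolute value extending the usual one on $\Q_v$. Put $n_v=[F_v:\Q_v]/[F:\Q]$. Vectors carry the maximum norm if $v$ is finite and the Hermitian norm otherwise. These norms define the absolute logarithmic height $h$ of projective points, of forms, and of subspaces (through Pl\"ucker coordinates). The distance between two points is
\[
d_v(P,Q)=\frac{\|P\wedge Q\|}{\|P\|\,\|Q\|}\le1 .
\]
We write $a\ll b$ if $a\le c_vb$ at every place $v$, where the $c_v\ge1$ are almost all equal to $1$ and $\sum n_v\log c_v$ is small. We write $a\asymp b$ if $a\ll b\ll a$. A small number of such inequalities may be multiplied. For real numbers, $\approx$ and $\lesssim$ denote equality and inequality up to a small error. \emph{The implied constants never depend on the variable points and forms, whatever their heights.}

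\begin{lemma}\label{disc}
There are constants $c_v$ as above with the following property. For each $v$ and each $Q\in X(\C_v)$, there is a vector $\gamma(z)$ of four power series which maps the disc $|z|<1$ to $X$, with $\gamma(0)=Q$, such that:
\begin{enumerate}
\item $\|\gamma\|\asymp1$ on the disc, and also on $|z|<2$ if $v$ is archimedean;
\item $d_v(\gamma(z),\gamma(z'))\asymp|z-z'|$ on the disc;
\item the image of the disc contains all $P\in X(\C_v)$ with $d_v(P,Q)<1/c_v$;
\item for $s\in W_e\otimes\C_v$, one of the first $e\delta+1$ Taylor coefficients of $s\circ\gamma$ is $\gg\|s\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the following observation. Suppose that some polynomials over $F$ in three variables, each of small size, have no common zero. Then at each point of the closed unit polydisc one of them is $\gg1$. Indeed, we may keep only a linearly independent subfamily $(f_i)$ with the same span, and it has a small number of members. The effective Nullstellensatz \cite{Ko} and Cramer's rule then give an identity $1=\sum a_if_i$ of small size.

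Permute the coordinates so that $Q=(1,Q_1,Q_2,Q_3)$ with $|Q_i|\le1$, and work in the chart $x_0=1$. As $X$ is smooth, the observation gives a Jacobian minor which is $\gg1$ at $Q$, say $\partial(F_1,F_2)/\partial(x_2,x_3)$. The coefficients of $F_1$ and $F_2$ are $\ll1$. The implicit function theorem, proved by contraction, therefore gives a polydisc around $Q$, with radii $\gg1$ and at most $1$, in which the set $F_1=F_2=0$ is a graph over $x_1$. This graph coincides with $X$ near $Q$, so it lies on $X$. Put $x_1=Q_1+\rho z$, where $\rho$ is the first radius, halved if $v$ is archimedean. This gives 1, 2 and 3.

The vector fields $\xi=\operatorname{grad}F_a\times\operatorname{grad}F_b$ are tangent to $X$, and at each point of $X$ in the chart one of them is nonzero. A nonzero $s\in W_e$ vanishes to order at most $e\delta$ at any point. So the linear map $s\mapsto(\xi^js(P))_{\xi,\,j\le e\delta}$ is injective for every $P\in X$ in the chart. By the observation, one of its maximal minors is $\gg1$ at $Q$. Hence $\|s\|\ll\max|\xi^js(Q)|$. Along $\gamma$ we have $\xi=u(z)\,d/dz$, and the coefficients of $u=\xi(x_1)/\rho$ are $\ll1$. This proves 4.
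\end{proof}

For $P,Q\in X(\overline\Q)$, let $PQ$ be the secant line, or the tangent line if $P=Q$. Put
\[
\lambda(P,Q)=h(P)+h(Q)-h(PQ).
\]
This is a Weil height for the diagonal of $X\times X$. For $P\ne Q$ it is the weighted sum of the $-\log d_v(P,Q)$ over the places of a field of definition. We extend $h$ additively and $\lambda$ biadditively to divisors.

\begin{lemma}\label{global}
\begin{enumerate}
\item For nonzero $s\in W_e\otimes\overline\Q$ and any $Q$, we have $\lambda(\dv s,Q)\approx h(s)+e\,h(Q)$.
\item For $Q$ outside $R$, we have $\lambda(Q,Q)\lesssim2h(Q)-\lambda(R,Q)$.
\item Let $P_1,\dots,P_m$ be distinct points which impose independent conditions on $W_e$. The space $W$ of forms in $W_e\otimes\overline\Q$ which vanish at them satisfies
\[
h(W)\lesssim e\sum_ih(P_i)-\sum_{i<j}\lambda(P_i,P_j).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\dv s=\sum P_i$. We claim that for all $Q\in X(\C_v)$,
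\begin{equation}\label{local}
\frac{|s(Q)|}{\|Q\|^e}\asymp\|s\|\prod_id_v(P_i,Q).
\end{equation}
Let $f=s\circ\gamma$, and let $z_i$ be its zeros in the disc. They correspond to the $P_i$ in the image of $\gamma$, and $|z_i|\asymp d_v(P_i,Q)$. The other $P_i$ have $d_v(P_i,Q)\asymp1$. Let $\mu$ be the supremum of $|f|$ on the disc. By lemma~\ref{disc}, $\mu\asymp\|s\|$.

If $v$ is finite, the Newton polygon gives $|f(0)|=\mu\prod|z_i|$. If $v$ is archimedean, write $f=Bu$, where $B$ is the Blaschke product of the $z_i$. Then $|u|\le\mu$ and $|f(0)|=|u(0)|\prod|z_i|$. By lemma~\ref{disc}(4) and Cauchy's inequality, there is a point $z$ with $|z|=1/2$ and $|u(z)|\ge|f(z)|\gg\mu$. Harnack's inequality gives $\log(\mu/|u(0)|)\le3\log(\mu/|u(z)|)$, so $|u(0)|\asymp\mu$. This proves \eqref{local}.

If $s(Q)\ne0$, part 1 follows from \eqref{local} and the product formula. Otherwise, take an algebraic parametrization $Q(t)=Q+tQ'+\cdots$, and write $s(Q(t))=at^l+\cdots$ with $a\ne0$. Apply \eqref{local} at $Q(t)$, divide by $|t|^l$, and let $t$ tend to $0$. This replaces $s(Q)$ by $a$, and each of the $l$ vanishing factors by $\|Q\wedge Q'\|/\|Q\|^2$. The product formula gives part 1 again.

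For part 2, let $\tau$ be the Pl\"ucker vector of the tangent at $Q$. It is proportional to $\gamma(0)\wedge\gamma'(0)$, which has norm $\asymp1$. The function $\gamma_0\gamma_1'-\gamma_1\gamma_0'$ is $\ll1$ on the disc and vanishes along $R=\sum R_i$. The argument for the upper bound in \eqref{local} gives $|\tau_{01}|/\|\tau\|\ll\prod d_v(R_i,Q)$. As $\tau_{01}\ne0$, we get $\lambda(R,Q)\lesssim h(\tau)$, which is part 2.

For part 3, let $\phi(P)$ be the vector of values at $P$ of the monomial basis of $W_e$. A subspace and its annihilator have the same height, so it suffices to show that
\[
\|\phi(P_1)\wedge\dots\wedge\phi(P_m)\|\ll\prod_i\|P_i\|^e\prod_{i<j}d_v(P_i,P_j).
\]
Join two of the points when their distance is less than $1/c_v$, or less than $1/(mc_v)$ if $v$ is archimedean. Points in different connected components are at distance $\gg1$, so we may treat one component at a time. Its points have the form $\gamma(z_i)$ for a single $\gamma$. The exterior product of the $\phi(\gamma(z_i))$ is $\prod_{i<j}(z_j-z_i)$ times an exterior product of divided differences of $\phi\circ\gamma$. These are $\ll1$ by lemma~\ref{disc}(1) and Cauchy's inequalities. We conclude by lemma~\ref{disc}(2).
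\end{proof}

\subsection{Size and Canonical Height}

The \emph{length} of a divisor is the sum of the absolute values of its multiplicities over $\overline\Q$. A divisor of small length may have any height.

\begin{proposition}\label{mumford}
For divisors $Z,Z'$ of degree zero and of small length, we have $\langle Z,Z'\rangle\approx-\lambda(Z,Z')$.
\end{proposition}
\begin{proof}
By Riemann--Roch, a function $f$ of small degree is a quotient of two elements of $W_e\otimes\overline\Q$ with $e$ small. As $\deg Z'=0$, lemma~\ref{global}(1) gives $\lambda(\dv f,Z')\approx0$. So it suffices to consider $\beta(c,c')=-\lambda(Z(c),Z(c'))$. It also follows that $|\beta(2c,c')-2\beta(c,c')|\le b$ for all $c,c'$, with $b$ small.

Mumford's formula (\cite{Mu}; \cite{BG}, \S9.4) states that $\beta-\langle\ ,\ \rangle$ is bounded by some constant depending on $X$. Hence $\langle c,c'\rangle=\lim2^{-i}\beta(2^ic,c')$. By telescoping, this limit is within $b$ of $\beta(c,c')$.
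\end{proof}

For a divisor $D$, let $jD\in J(\overline\Q)\otimes\Q$ be the class of $D-(\deg D/\delta)H$. Lemma~\ref{global}(1) gives $\lambda(H,Q)\approx h(Q)$. So, for divisors of small length,
\begin{equation}\label{mum}
\lambda(D,D')\approx\frac{\deg D'\;h(D)+\deg D\;h(D')}{\delta}-\langle jD,jD'\rangle .
\end{equation}
In particular $|jo|$ and $|jR|$ are small.

\begin{proposition}\label{size}
The size of $c\in J(F)$ is bounded by a polynomial in $|c|$ and in the size of $X$.
\end{proposition}
\begin{proof}
Put $m=2g+1$. The class $mo-c$ is very ample. It therefore contains an effective divisor $D=\sum P_i$ over $F$, without multiple points and disjoint from $R$. We make no assumption on $h(D)$. By Riemann--Roch, $D$ imposes independent conditions on $W_\delta$, and the space $W$ of forms vanishing on $D$ has dimension $r=\delta^2-m+1-g$. Parts 3 and 2 of lemma~\ref{global}, followed by \eqref{mum}, give
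\begin{align*}
h(W)&\lesssim\delta\,h(D)-\tfrac12\lambda(D,D)+\tfrac12\sum\lambda(P_i,P_i)\\
&\lesssim(\delta+1)h(D)-\tfrac12\lambda(D+R,D)\\
&\approx\frac r\delta\,h(D)+\tfrac12\langle jD+jR,jD\rangle .
\end{align*}
The Siegel lemma of Bombieri and Vaaler (\cite{BG}, \S2.9) gives a nonzero $s\in W$, defined over $F$, with
\[
h(s)\le\frac{h(W)}r+\frac12\log\dim W_\delta+\frac{\log|\operatorname{disc}F|}{2[F:\Q]} .
\]
The last two terms are small. Two applications of lemma~\ref{global}(1) give $h(\dv s)\approx\lambda(\dv s,H)\approx\delta\,h(s)$. Write $\dv s=D+D'$. The terms in $h(D)$ cancel, and we are left with
\[
h(D')\lesssim\frac\delta{2r}\langle jD+jR,jD\rangle,\qquad jD=m\,jo-c .
\]
The height of the Chow form of $D'$ is $\approx h(D')$. So $c$ is the class of the divisor $mo-\delta H+D'$, whose size is polynomially bounded. The encoding of $c$ is obtained from this divisor in polynomial time, so its size is polynomially bounded as well.
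\end{proof}

\begin{corollary}\label{oracle}
\begin{enumerate}
\item A class has small size if and only if it has small norm. For two such classes, $\langle c,c'\rangle$ can be computed within $\varepsilon$ in time polynomial in the size of the input and in $1/\varepsilon$.
\item There is a small $B$ such that every torsion point of $J(F)$ has order at most $2^B$, and every other point has norm at least $2^{-B}$.
\end{enumerate}
\end{corollary}
\begin{proof}
We can compute $\lambda(Z(c),Z(c'))$ up to a small error by taking the pairs of points one Galois orbit at a time. Each pair is defined over a field $L$ of small degree. The height of a point $(a_i)$ over $L$ is, up to a bounded error, the height of the polynomial $N_{L/\Q}(\sum a_iT^i)$ divided by $[L:\Q]$. So proposition~\ref{mumford} gives $\langle c,c'\rangle$ up to a small error $b$, and it shows that a class of small size has small norm. The converse is proposition~\ref{size}. To improve the precision, compute $Nc$ for $N=\lceil b/\varepsilon\rceil$ by successive additions, and estimate $\langle Nc,c'\rangle/N$. Proposition~\ref{size} bounds all intermediate sizes.

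By proposition~\ref{size}, there are at most $2^B$ classes of norm at most $1$, with $B$ small. Part 2 follows by considering the multiples of a point.
\end{proof}

\subsection{Finding the Relations}

Lattice reduction would need the pairing to exponential precision, which corollary~\ref{oracle} does not provide. We use instead repeated doubling, and we keep the norms small by a variant of Babai's nearest plane method \cite{Ba}.

\begin{theorem}\label{relations}
Given $X$ and $c_1,\dots,c_r\in J(F)$, one can compute in polynomial time a basis of the space of $\Q$-linear relations between the $c_i$ in $J(F)\otimes\Q$.
\end{theorem}
\begin{proof}
Choose a small integer $M\ge4$ with $|c_i|\le M$ for all $i$, and put $N=2rM$. By corollary~\ref{oracle}(2) and Minkowski's theorem, the lattice generated by any subfamily of the $c_i$ has covolume between $(2^{-B}/r)^r$ and $M^r$. So there is a small integer $B'$ with two properties. First, the distance from a $c_i$ to the span of a subfamily is zero or at least $2^{-B'}$. Second, if $c_i$ lies in the span of an independent subfamily, its coefficients have denominators at most $2^{B'}$.

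We treat the $c_i$ in turn. Let $p_1,\dots,p_s$ be the independent ones found so far. \emph{Coordinates} will refer to the orthonormal family obtained from them by the Gram--Schmidt process. For each $i\le s$ we keep two integer combinations $b_i$ and $u_i$ of $p_1,\dots,p_i$. The $i$-th coordinate of $b_i$ lies in $[1,M]$, that of $u_i$ lies in $[N,NM]$, and their other coordinates are at most $M$ in absolute value.

\emph{Measuring.} The coordinate matrix of the $u_i$ is the product of a matrix within $1/2$ of the identity and a diagonal matrix with entries in $[N,NM]$. So their Gram matrix and its inverse have small norm. The coordinates of a class $w$ of small norm, and its squared distance to the span of the $p_i$, are therefore Lipschitz functions of the pairings between $w,u_1,\dots,u_s$, with small Lipschitz constants. By corollary~\ref{oracle}(1), we can compute the coordinates and the distance within $1/10$.

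\emph{Reducing.} Let $w$ have small norm. For $i=s,\dots,1$ perform the following pass. First subtract multiples of $u_i,u_{i-1},\dots,u_1$, in this order, to bring the corresponding coordinates into $[-NM,NM]$. Then subtract a multiple of $b_i$ to bring the $i$-th coordinate into $[-M,M]$. Multiples are subtracted one term at a time, with a measurement after each. The result $\operatorname{red}(w)$ has all its coordinates in $[-M,M]$.

Let $\mu$ bound the coordinates at the start of a pass. Subtracting the multiple of one $u_l$ replaces $\mu$ by at most $\mu(1+M/N)+M$. So the coordinates stay below $2(\mu+rM)$ until $b_i$ is used. From then on they are at most $3NM^2$, whatever $\mu$ was. Thus all intermediate classes have small norm, hence small size, and the number of additions is small.

\emph{The next class $c$.} Put $w_0=\operatorname{red}(c)$ and $w_{l+1}=\operatorname{red}(2w_l)$, for $l<K=3B'+\lceil\log_2(4rM)\rceil$. The distance from $w_l$ to the span of the $p_i$ doubles at each step. Stop as soon as its computed value exceeds $3/2$. The true distance then lies in $[1,M]$, and we put
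\[
p_{s+1}=c,\qquad b_{s+1}=w_l,\qquad u_{s+1}=\operatorname{red}(Nw_l).
\]
If we never stop, then $c$ lies in the span. In that case we know integers $a_i$ with $2^Kc=\sum a_ip_i+w_K$, and $|w_K|\le rM$. The coefficients of $w_K$ on the $p_i$ are at most $rM2^{B'}$. So $2^{-K}a_i$ is within $2^{-2B'-2}$ of the $i$-th coefficient of $c$, and continued fractions recover this coefficient exactly.

The bounds on the norms do not depend on the stage. The total number of additions is therefore small, and the integer coefficients that we record have small size.
\end{proof}

\subsection{Abel's Problem}

Let $Z$ be a divisor over $F$ with rational multiplicities. We call it \emph{torsion} if $NZ=\dv f$ for some integer $N\ge1$, and we then put $\omega_Z=df/(Nf)$. This differential depends linearly on $Z$. The degree of $f$ may be exponentially large, and we shall compute neither $f$ nor $N$.

\begin{lemma}\label{omega}
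Let $Z$ be a torsion divisor, with multiplicities written in binary. Any small number of coefficients of the expansion of $\omega_Z$ at $o$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
Let $w(Z)$ be the vector of the coordinates over $\Q$ of these coefficients. After clearing denominators, write $Z=\sum n_iZ_i$, where the $n_i$ are nonnegative integers and the $Z_i$ have degree zero, small length and small size. Put $Z^{(l)}=\sum\lfloor n_i/2^l\rfloor Z_i$, and let $c_l$ be its class. As $Z$ has norm zero, we have $|c_l|\le\sum|Z_i|$. So the $c_l$ have small size, and we compute them in order of decreasing $l$. The divisors
\[
\Theta_l=Z^{(l)}-2Z^{(l+1)}+2Z(c_{l+1})-Z(c_l)
\]
are principal, of small length and of small size. Hence each $w(\Theta_l)$ can be computed directly. Since $Z=Z(c_0)+\sum2^l\Theta_l$, it remains to find $w(Z(c))$ for a torsion class $c$.

Apply the last identity to the divisor $NZ(c)$, where $N\le2^B$ is the order of $c$. It shows that there is a small $B''$ such that, for \emph{every} torsion class $c\in J(F)$, the entries of $w(Z(c))$ have numerators and denominators at most $2^{B''}$. On the other hand,
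\[
w(Z(c))=\sum_{l<K}2^{-l-1}\,w\bigl(2Z(2^lc)-Z(2^{l+1}c)\bigr)+2^{-K}w(Z(2^Kc)).
\]
The divisors in the sum are principal and have small size. For $K=3B''+2$ the last term is at most $2^{-2B''-2}$. So continued fractions recover $w(Z(c))$ from the sum.
\end{proof}

\begin{theorem}\label{abel}
Given a finite extension $L$ of $F(x)$ and $\alpha_1,\dots,\alpha_r\in L$, one can compute in polynomial time the space of all $m\in\Q^r$ such that $\sum m_i\alpha_i=f'/f$ for some nonzero algebraic function $f$.
\end{theorem}
\begin{proof}
Adjoin to $L$ the residue field of one place of small size. We obtain the function field of a curve $X$ as above. Put $\omega_m=\sum m_i\alpha_i\,dx$. If $\omega_m=df/f$ with $f$ algebraic, take the norm of $f$ down to $C(X)$. This shows that $m$ is a solution if and only if the following three conditions hold.
\begin{enumerate}
\item The poles of $\omega_m$ are simple and its residues are rational.
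\item The divisor $Z_m$ of its residues is torsion.
\item We have $\omega_m=\omega_{Z_m}$.
\end{enumerate}
Condition 1 gives $\Q$-linear equations in the residue field of each closed point $P$ where some $\alpha_i\,dx$ has a pole. Theorem~\ref{relations}, applied to the classes of the divisors $P-(\deg P)o$, turns condition 2 into linear equations. On the resulting space, $\omega_m-\omega_{Z_m}$ is holomorphic and linear in $m$. It is zero as soon as it vanishes to order $2g$ at $o$. We apply lemma~\ref{omega} to a basis of this space and solve one more linear system.
\end{proof}

\subsection{Relations between Conjugates}

We shall need the relations between all the conjugates of an algebraic function. They may generate a field of degree $n!$. The next lemma avoids this field.

Let $\cl K$ be an \'etale algebra of degree $m$ over $\kappa$, where $\kappa$ is $F$ or $F(x)$. Identify $\cl K\otimes\overline\kappa$ with $\overline\kappa^{\,m}$. The absolute Galois group $\Gamma$ of $\kappa$ permutes the $m$ factors. Let $\cl R\subset\Mat(m,\Q)$ be the commutant of these permutations. It preserves $\cl K$.

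\begin{lemma}\label{hecke}
The action on $\cl K$ of a basis of $\cl R$ can be computed in polynomial time. Let $\Lambda\subset\Q^m$ be a $\Gamma$-stable subspace, and let $\cl J$ be the space of all $T\in\cl R$ whose rows lie in $\Lambda$. Then $\cl J$ contains the orthogonal projector onto $\Lambda$, and $\Lambda^\perp=\bigcap_{T\in\cl J}\ker T$.
\end{lemma}
\begin{proof}
The incidence matrices of the orbits of $\Gamma$ on pairs form a basis of $\cl R$. These orbits correspond to the primitive idempotents $\theta$ of $\cl K\otimes_\kappa\cl K$. The matrix attached to $\theta$ acts by $a\mapsto(\mathrm{id}\otimes\Tr)(\theta\cdot(1\otimes a))$. Permutations are orthogonal, so the projector onto $\Lambda$ commutes with $\Gamma$. The last assertion follows.
\end{proof}

\begin{corollary}\label{elementary}
Given a finite extension $L$ of $F(x)$ and $\alpha\in L$, one can decide in polynomial time whether $\int\alpha\,dx$ is elementary.
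\end{corollary}
\begin{proof}
Pass to a curve $X$ as before, and put $\omega=\alpha\,dx$. Let $\cl K$ be the $F$-algebra of functions on the set of poles of $\omega$. Let $\rho\in\cl K$ be the residue function, and let $\Lambda$ be the space of rational linear relations between its values. Then $\cl J=\{T\in\cl R:T\rho=0\}$ is found by linear algebra. The projector onto $\Lambda$ is the orthogonal projection of $\Id$ onto $\cl J$, for the usual scalar product of matrices. So we obtain the projector $\Pi$ onto $\Lambda^\perp$. Its column at a pole $P$ is a divisor $Z_P$ of degree zero defined over $F(P)$, and $\rho=\sum\rho(P)Z_P$.

By Liouville's theorem, the integral is elementary if and only if $\omega=df_0+\sum c_i\,df_i/f_i$, with $f_i\in C(X)$ and with constants $c_i$ linearly independent over $\Q$. In that case the divisors of the $f_i$, $i\ge1$, span $\Lambda^\perp$. So the integral is elementary if and only if every $Z_P$ is torsion and $\omega-\sum\rho(P)\omega_{Z_P}$ is exact. Theorem~\ref{relations}, applied over $F(P)$, decides the first condition. The sum in the second is a sum of traces from the fields $F(P)$, and lemma~\ref{omega} gives its expansion at $o$. A primitive must lie in the Riemann--Roch space of the polar divisor of $\omega$. Exactness is therefore a linear problem on a small number of coefficients.
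\end{proof}

\section{The Lie Algebra when $G$ is Reductive}\label{s:red}

\subsection{The Derived Algebra}

The Lie algebra $\g$ corresponds to a submodule of $\End\cl M$; this is the starting point of \cite{BCDW}. We locate it, up to its centre, with a bounded number of tensor powers. The idea of recognizing a group from small tensor powers is due to Larsen and Katz. We use it in the following form.

\begin{proposition}[Guralnick, Tiep \cite{GT}, theorem 1.4]\label{GT}
Let $d\ge7$, let $\cl G$ be $GL_d(\C)$, $O_d(\C)$ or $Sp_d(\C)$, and let $\Phi\subset\cl G$ be a finite subgroup. Then $\Phi$ has an invariant in $\End(\C^d)^{\otimes4}$ which is not an invariant of $\cl G$.
\end{proposition}

\begin{lemma}\label{finite}
There is an absolute constant $\tau$ with the following property. Let $\s$ be a simple Lie algebra and let $\Phi$ be a finite group of automorphisms of $\s$. Then, for some $j$ with $1\le j\le\tau$, the space $\s^{\otimes j}$ has a $\Phi$-stable subspace which is not $\s$-stable.
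\end{lemma}
\begin{proof}
Suppose first that $\s$ is $\mathfrak{sl}_d$, $\mathfrak{so}_d$ or $\mathfrak{sp}_d$ with $d\ge9$. The subgroup $\Phi_0$ of inner automorphisms has index at most $2$ in $\Phi$. The product of matrices maps $\s\otimes\s$ onto $\End(C^d)$, so $\End(C^d)^{\otimes4}$ is a direct summand of $\s^{\otimes8}$. As $d>8$, the invariants of $\s$ in this summand are those of $GL_d$, $O_d$ or $Sp_d$. Apply proposition~\ref{GT} to the preimage of $\Phi_0$ in $SL_d$, $SO_d$ or $Sp_d$. It shows that $\s$ does not kill all the $\Phi_0$-invariants of $\s^{\otimes8}$. These invariants form a sum of $\Phi$-stable lines. One of these lines is not killed by $\s$, so it is not $\s$-stable.

In all other cases $\dim\s\le248$. By Jordan's theorem, $\Phi$ has an abelian subgroup of index at most an absolute constant $j$. So the irreducible representations of $\Phi$ have dimension at most $j$. But $\s^{\otimes j}$ contains the irreducible $\s$-module whose highest weight is $j$ times the highest root, and this module has dimension greater than $j$. Hence the irreducible $\Phi$-submodules of $\s^{\otimes j}$ cannot all be $\s$-stable.
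\end{proof}

Let $\rho$ be the representation of $GL_n$ on $V\oplus\bigoplus_{j=1}^\tau\End(V)^{\otimes j}$. Let $\cl A$ be the algebra spanned by $\rho(G)$, and put
\[
\h=\{N\in\Mat(n,C):d\rho(N)\in\cl A\}.
\]
By lemma~\ref{expo} and proposition~\ref{span}, $\h$ is defined over $F$ and is computed in polynomial time.

\begin{lemma}\label{derived}
If $G$ is reductive, then $\h$ is the Lie algebra of a reductive group containing $G$, and $[\h,\h]\subset\g\subset\h$.
\end{lemma}
\begin{proof}
The group $H=\rho^{-1}(\cl A^\times)$ contains $G$ and has Lie algebra $\h$. Every $G$-stable subspace of the representation $\rho$ is $H$-stable. Hence $V$ is a semisimple $H$-module, $H$ is reductive, and $\g$ is an ideal of $\h$.

Suppose that a simple ideal $\s$ of $\h$ is not contained in $\g$. Then $[\g,\s]=0$, so the stabilizer of $\s$ in $G$ acts on $\s$ through a finite group $\Phi$. Let $W\subset\s^{\otimes j}$ be $\Phi$-stable, with $1\le j\le\tau$. The space $\sum_{g\in G}gW$ is $G$-stable, hence $\s$-stable. The distinct conjugates of $\s$ are in direct sum, so this space meets $\s^{\otimes j}$ exactly in $W$. Thus $W$ is $\s$-stable, contrary to lemma~\ref{finite}.
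\end{proof}

\subsection{The Centre}

\begin{proposition}\label{reductive}
If $G$ is reductive, then $\g$ is defined over $F$ and can be computed in polynomial time.
\end{proposition}
\begin{proof}
Let $\z$ be the centre of $\h$. By lemma~\ref{derived}, $\g=[\h,\h]\oplus(\g\cap\z)$. Let $\cl C$ be the associative algebra generated by $\z$ and $\Id$. It is commutative, semisimple and stable under conjugation by $G$. Let $e_1,\dots,e_m$ be its primitive idempotents over $C$; we do not compute them. By proposition~\ref{span}, compute the submodule $\cl K\subset\Mat(n,F(x))$ of $\End\cl M$ with fibre $\cl C$. It is an \'etale $F(x)$-algebra, and the primitive idempotents of $\cl K\otimes\overline k$ are the $\hat Ue_i\hat U^{-1}$.

The connection of $\End\cl M$ induces on $\cl K$ the unique extension of the derivation of $F(x)$. So, for each field factor $L$ of $\cl K$, the corresponding summand of $F(x)^n$ is a differential module over $L$. Choose an $L$-basis of it and write its connection as $\partial-A_L$. Let $\alpha\in\cl K$ have components $\Tr A_L$, and let $\nu\in\cl K$ have as components the dimensions of the $A_L$. Write $(\alpha_i)$ and $(\nu_i)$ for their images in $\overline k^{\,m}$. Then $\nu_i=\dim e_iV$.

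The Galois group over $\overline k$ is $G^\circ$. It acts on a nonzero solution of $y'=\alpha_iy$ by the character $\chi_i=\det|_{e_iV}$. So a product $\prod\chi_i^{l_i}$ is trivial on $G^\circ$ if and only if $l$ lies in
\[
\Lambda=\Bigl\{l\in\Q^m:\ \sum l_i\alpha_i=f'/f\ \text{ for some }f\in\overline k^{\,\times}\Bigr\}.
\]
Hence the map $(d\chi_i)$ sends $\g$ onto $\Lambda^\perp\otimes C$. This map kills $[\h,\h]$, and it sends $\sum c_ie_i$ to $(\nu_ic_i)$. It follows that
\[
\g\cap\z=\Bigl\{\sum c_ie_i:\ (\nu_ic_i)\in\Lambda^\perp\otimes C\Bigr\}.
\]

The space $\Lambda$ is stable under the absolute Galois group of $F(x)$. In the notation of lemma~\ref{hecke}, $T$ lies in $\cl J$ if and only if the component of $T\alpha$ in each factor $L$ is the logarithmic derivative of an algebraic function. So theorem~\ref{abel}, applied in each $L$ to the images of $\alpha$ under a basis of $\cl R$, computes $\cl J$. Finally, $\g\cap\z$ is the fibre of the submodule
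\[
\{a\in\cl K:\ T(\nu a)=0\ \text{ for all }T\in\cl J\}.\qedhere
\]
\end{proof}

\section{A Procedure for Arbitrary Systems}\label{s:gen}

The unipotent radical is governed by rational solutions of inhomogeneous equations, as in Berman and Singer \cite{BS} and in \cite{DW}. The procedure of \cite{DW} starts from a reduced form of the diagonal part, which may need an extension of exponential degree. We stay over $F(x)$.

\subsection{A Normal Form}

By proposition~\ref{span}, compute the algebra spanned by $G$ in $\Mat(n,C)$. Its radical $\mathfrak r$ is the kernel of the trace form. The spaces $\mathfrak r^iV$ are $G$-stable, with semisimple successive quotients. Lift a basis adapted to them to polynomial vectors of the corresponding submodules. We obtain a matrix $P$ of small size, invertible at $0$, such that
\[
P[A]=A_0+A_1+\dots+A_{n-1}.
\]
Here $A_i$ lies on the $i$-th block superdiagonal, and $[A_0]$ is completely reducible. Let $\hat U_0$, $G_0$ and $\g_0$ be the objects attached to $[A_0]$. The group $G_0$ is reductive.

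Let $\n$ be the space of strictly block upper triangular matrices. With the connection $\nabla Z=Z'-[A_0,Z]$, the space $\n(F(x))$ is a completely reducible differential module. Its algebra of endomorphisms $\cl E$ is therefore semisimple. Let $\cl I$ be the image of $\nabla$.

\begin{lemma}\label{normal}
One can compute in polynomial time a matrix $Q\in\Id+\n(F(x))$, regular at $0$, such that $(PQ)[A]=A_0+\eta$ with $\eta\in\n(F(x))$ and $\cl E\eta\cap\cl I=0$.
\end{lemma}
\begin{proof}
Let $\cl P_m$ be the space of elements of $\n(F(x))$ which have poles of order at most $m$ at $\infty$ and at the poles of $P[A]$, and no other poles. By lemma~\ref{expo}, there is a small $c\ge1$ such that $A_i\in\cl P_c$ for $i\ge1$, $\cl E\cl P_m\subset\cl P_{m+c}$ and $\nabla^{-1}(\cl P_m)\subset\cl P_{m+c}$. So linear algebra gives $\cl E$, the spaces $\cl F_m=\cl E\cl P_m$, and the spaces $\cl F_m\cap\cl I$. Put $\cl F_{-1}=0$.

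For $0\le m\le6nc$, choose an $\cl E$-stable complement $\cl H_m$ of $\cl F_{m-1}+(\cl F_m\cap\cl I)$ in $\cl F_m$. It is the kernel of an $\cl E$-linear projector, which is found by solving a linear system. These computations are independent of one another. By induction,
\[
\cl F_m=\cl H_0\oplus\dots\oplus\cl H_m\oplus(\cl F_m\cap\cl I).
\]
So $\cl H=\bigoplus\cl H_m$ is $\cl E$-stable and $\cl H\cap\cl I=0$. We obtain linear maps $\pi$ and $\sigma$ on $\cl P_{6nc}$, of small size, with $f=\pi f+\nabla\sigma f$ and $\pi f\in\cl H$. Both send $\cl P_m$ into $\cl P_{m+2c}$. The projections onto the superdiagonals belong to $\cl E$. Hence $\pi$ preserves each superdiagonal, and we can choose $\sigma$ to do so too.

For $i=1,\dots,n-1$, put
\[
f_i=A_i+\sum_{0<l<i}(A_lQ_{i-l}-Q_{i-l}\eta_l),\qquad \eta_i=\pi f_i,\qquad Q_i=\sigma f_i .
\]
By induction, $Q_i$ and $\eta_i$ lie in $\cl P_{(6i-3)c}$, so the recursion is well defined. Put $Q=\Id+\sum Q_i$ and $\eta=\sum\eta_i\in\cl H$. The equations $\nabla Q_i+\eta_i=f_i$ say exactly that $P[A]\,Q-Q'=Q(A_0+\eta)$.

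It remains to bound the sizes. When the recursion is expanded, $Q_i$ and $\eta_i$ are sums of at most $(2n)^{2i}$ terms. Each term is obtained from at most $i$ of the $A_l$ by at most $2i$ applications of fixed linear or bilinear maps of small size. The terms therefore have a common denominator of small size and numerators of small size, and so do their sums.
\end{proof}

Let $\cl V$ be the submodule generated by $\eta$. It is spanned by the $\nabla^i\eta$ with $i<\dim\n$. Let $\mathfrak v\subset\n$ be its fibre, and let $\uu$ be the Lie algebra generated by $\mathfrak v$.

\begin{proposition}\label{unipotent}
The Lie algebra of the Galois group of $[A_0+\eta]$ is $\g_0\oplus\uu$.
\end{proposition}
\begin{proof}
The group $G_0$ normalizes $N=\exp\uu$. Write the normalized fundamental matrix of $[A_0+\eta]$ as $\hat U_0W$. Then $W'=\xi W$ and $W(0)=\Id$, where $\xi=\hat U_0^{-1}\eta\hat U_0$ has its coefficients in $\mathfrak v$. So $W\in N(C[[x]])$. Let $K_0=k(\hat U_0)$ and $K=K_0(W)$ be the two Picard--Vessiot fields, and let $\tilde G$ be the Galois group of $K/k$. An automorphism $\sigma$ which restricts to $g_0\in G_0$ has matrix $W^{-1}g_0\sigma(W)$. Hence $\tilde G\subset NG_0$, the group $\tilde G$ maps onto $G_0$, and $\tilde G\cap N$ is the Galois group of $K/K_0$. We must show that $\tilde G\cap N=N$.

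Suppose not. As $N$ is nilpotent, the image of $\tilde G\cap N$ in $N/[N,N]$ is a proper subspace, and it is $G_0$-stable. Let $\uu_1\subsetneq\uu$ be its preimage. Since $G_0$ is reductive, there is a $G_0$-equivariant endomorphism $\phi$ of $\n$ whose kernel on $\uu$ is $\uu_1$. It corresponds to an element $\tilde\phi$ of $\cl E\otimes C$.

The map $\phi\circ\log$ is a homomorphism from $N$ to a vector group, and it kills $\tilde G\cap N$. So $w=\phi(\log W)$ has its entries in $K_0$, and $w'=\phi(\xi)$. Then $Z=\hat U_0w\hat U_0^{-1}$ satisfies $\nabla Z=\tilde\phi(\eta)$. The solutions of this equation over $K_0$ form a finite-dimensional affine space, on which the reductive group $G_0$ acts algebraically. There is a fixed point, that is, a rational solution. By lemma~\ref{normal}, $\tilde\phi(\eta)=0$. So $\tilde\phi$ kills $\cl V$, and $\mathfrak v\subset\uu_1$. This is impossible, since $\uu_1$ is a proper subalgebra of $\uu$.
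\end{proof}

\subsection{The Procedure}

\noindent{\bf Lie algebra procedure}
\begin{enumerate}
\item Compute a bound for $E(A)$ by lemma~\ref{findE}.
\item Compute the block triangular form $P[A]$, with diagonal part $A_0$.
\item Compute $\g_0$ by proposition~\ref{reductive}.
\item Compute $Q$ and $\eta$ by lemma~\ref{normal}, and then compute $\uu$.
\item Return $T(\g_0\oplus\uu)T^{-1}$, where $T=P(0)Q(0)$.
\end{enumerate}

\begin{theorem}\label{main}
Let $F$ be a number field and let $A\in\Mat(n,F(x))$. The procedure returns a basis, with entries in $F$, of the Lie algebra of the differential Galois group of $[A]$ over $\overline\Q(x)$. It is deterministic. Its number of bit operations is bounded by a polynomial, with absolute constants, in $n$, in the sizes of $F$ and $A$, and in $E(A)$.
\end{theorem}
\begin{proof}
Let $\tilde U$ be the normalized fundamental matrix of $[A_0+\eta]$. Then $\hat U=PQ\tilde UT^{-1}$, so the output is $\g$ by proposition~\ref{unipotent}. By lemma~\ref{expo}, $E(A_0)$ is small. Each of the five steps therefore takes polynomial time.
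\end{proof}

\begin{corollary}\label{decide}
Within the same bound, one can compute the transcendence degree of the Picard--Vessiot extension and decide each of the following properties:
\begin{enumerate}
\item the system $[A]$ is in reduced form;
\item all its solutions are algebraic;
\item the solution with a given initial value $v\in F^n$ at $0$ is algebraic;
\item all its solutions are Liouvillian;
\item the group $G^\circ$ is abelian.
\end{enumerate}
\end{corollary}
\begin{proof}
The transcendence degree is $\dim\g$. The five properties mean respectively that $A\in\g(k)$, that $\g=0$, that $\g v=0$, that $\g$ is solvable, and that $\g$ is abelian (\cite{PS}, chap.~1).
\end{proof}

\subsection{Reduced Forms}

A system in reduced form has a connected Galois group over its field of coefficients \cite{ACW}. So the entries of a reduction matrix generate an extension of $k$ of degree at least $|G/G^\circ|$, which can be $n!$. This field cannot be written down in dense form in polynomial time. We give the reduction matrix as a power series instead.

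\begin{corollary}\label{reduction}
Let $\mathfrak m$ be a linear complement of $\g$ in $\Mat(n,C)$, spanned by elementary matrices. There is a unique $P\in\Id+x\,\mathfrak m[[x]]$ such that $P[A]\in\g[[x]]$. It is algebraic over $F(x)$, and is thus a reduction matrix. The first $N$ terms of $P$ and of the reduced form $P[A]$ can be computed in time polynomial in $N$ and in the parameters of theorem~\ref{main}.
\end{corollary}
\begin{proof}
Put $B=P[A]$, so that $P'+PB=AP$. The derivatives at $0$ satisfy
\[
P^{(j+1)}+B^{(j)}=\sum_{i\le j}\binom jiA^{(i)}P^{(j-i)}-\sum_{i<j}\binom jiP^{(j-i)}B^{(i)} .
\]
This determines $P^{(j+1)}\in\mathfrak m$ and $B^{(j)}\in\g$ by induction, over $F$. The sizes are bounded as in lemma~\ref{normal}.

The affine space $\Id+\mathfrak m$ is transversal to $G^\circ$ at $\Id$. By Hensel's lemma, there is $g\in G^\circ(C[[x]])$ with $g(0)=\Id$ and $\hat Ug\in\Id+\mathfrak m[[x]]$. Then $(\hat Ug)[A]=-g^{-1}g'\in\g[[x]]$, so $P=\hat Ug$. Now $\hat UG$ is the Picard--Vessiot torsor, which is a variety defined over $k$. By transversality, $P$ is an isolated point of its intersection with $\Id+\mathfrak m$. Hence $P$ is algebraic.
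\end{proof}

\section{Examples}

\subsection{A Dihedral Case}

The system with matrix
\[
A=\begin{pmatrix}0&1\\x&\frac1{2x}\end{pmatrix}
\]
is treated in \cite{ACW} by means of invariants. We take $x=1$ as base point. Here $\h$ is abelian, and $\cl K$ is generated by $\theta=\left(\begin{smallmatrix}0&1\\x&0\end{smallmatrix}\right)$, so that $\cl K\simeq\Q(\sqrt x)$. With the first basis vector as a $\cl K$-basis, we get $\alpha=\sqrt x$ and $\nu=1$. The algebra $\cl R$ is spanned by $1$ and the conjugation $\iota$. The form $\sqrt x\,dx$ has a multiple pole, so $\cl J=\Q(1+\iota)$. The kernel of $1+\iota$ is spanned by $\theta$. Hence $\g$ is spanned by $\theta(1)=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, in agreement with the reduced form found in \cite{ACW}.

\subsection{A Case Decided by the Jacobian}

Let $f$ be a separable cubic polynomial with $f(0)=1$, and let
\[
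A=\begin{pmatrix}0&\frac1{xf}\\[2pt]\frac1x&\frac{f'}{2f}\end{pmatrix}.
\]
The solutions are spanned by the vectors ${}^t(u,yu)$, where $y=\pm\sqrt f$ and $du/u=\omega=dx/(xy)$. On the curve $y^2=f$, the form $\omega$ has simple poles and residue divisor $Z=(0,1)-(0,-1)$. So the first condition in the proof of theorem~\ref{abel} holds for every $f$.

For $f=x^3+1$ we have $3\omega=d\log\frac{y-1}{y+1}$. The other two conditions hold as well, and $\g=0$. For $f=x^3+x+1$, the class of $Z$ is the point $(\frac14,-\frac98)$, which has infinite order by the Nagell--Lutz theorem. The second condition fails, and $G^\circ$ is a torus of dimension one.

\end{document}
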